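\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\title{What is the continuum limit of a lattice W-algebra?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ii}{\mathrm i}
\newcommand{\ev}{\mathsf e}
\newcommand{\sh}{\mathsf s}
\newcommand{\sD}{\mathsf D}
\newcommand{\bj}{\mathbf j}
\newcommand{\bw}{\mathbf w}
\newcommand{\bc}{\mathbf c}
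\newcommand{\bm}{\mathbf m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\begin{abstract}
We embed the quantum lattice $W$-algebra of a simply laced Lie algebra, at any coupling $0<b^2<1/2$, into the local observables of the corresponding continuous $W$-algebra. We then show that the lattice algebras become dense as the spacing tends to zero, and that every field of the continuous $W$-algebra is the scaling limit of a lattice observable.
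\end{abstract}
\maketitle

\tableofcontents

\section{Introduction and Background}

The second Adler-Gelfand-Dickey bracket on differential operators of order $m$ is the semi-classical limit of a vertex algebra, the $W_m$-algebra, which for $m=2$ is the Virasoro algebra. The bracket has a lattice counterpart, a Poisson structure on projective classes of polygons in $\RP^{m-1}$. It was found for $m=2$ by Faddeev, Takhtajan and Volkov \cite{FT,Vo}, and for $m=3$ by Belov and Chaltikian \cite{BC}. In general it comes from a discrete Drinfeld-Sokolov reduction \cite{FRS,MW}, or from the Poisson-Lie group of pseudo-difference operators. Izosimov and Mar\'i Beffa \cite{IM} introduced the second construction and proved that it agrees with that of \cite{MW}.

These structures were invented in order to regularize Liouville and Toda quantum field theories without destroying their symmetry. This paper asks whether the regularization can be removed. Does the \emph{quantum} lattice algebra, at a fixed value of Planck's constant, tend to the vertex algebra as the spacing goes to zero? We prove that it does. We first describe the two algebras and what is known about their relation.

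Throughout, $\g$ is a simply laced simple Lie algebra of rank $\ell$ and Coxeter number $h$. Its simple roots $\alpha_i$ span a Euclidean space $\h$, with $(\alpha_i,\alpha_i)=2$, and $\rho$ is the Weyl vector. We fix $b>0$ and assume
\[
\gamma:=2b^2<1 .
\]
We also put $\beta_i:=b\alpha_i$ and $Q:=(b+b^{-1})\rho$.

The quantum lattice algebra is due to Feigin, see \cite{Pu}. For $\mathfrak{sl}_2$ see also \cite{Ba,FV}. At each site $n\in\Z$ take positive operators $y_{i,n}=e^{\xi_{i,n}}$, $1\le i\le\ell$, with
\begin{equation}\label{eq:lattice}
[\xi_{i,n},\xi_{j,n'}]=\ii\pi b^2(\alpha_i,\alpha_j)\qquad\text{if } n<n',\text{ or } n=n' \text{ and } i<j .
\end{equation}
We group the sites into cells of $h$ consecutive sites. The operators in a finite run of cells generate a type I factor (Proposition \ref{prop:factor}), so the following bounded version of Feigin's definition does not depend on a representation.

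\begin{definition}\label{def:lattice}
For integers $n<n'$, consider the von Neumann algebra generated by the $y_{i,k}$ with $hn\le k<hn'$. Let $\cL(n,n')$ consist of those of its elements which are invariant under all rescalings $y_{i,k}\mapsto c_iy_{i,k}$, $c_i>0$, and commute with the $\ell$ sums $\sum_{hn\le k<hn'}y_{i,k}$. The \emph{quantum lattice $W$-algebra} is $\cL:=\bigcup\cL(n,n')$. We write $\tau$ for the shift of $\cL$ by one cell.
\end{definition}

For $\g=\mathfrak{sl}_m$ this quantizes the bracket of \cite{IM}, see Remark \ref{rem:classical}.

On the continuous side, let $\phi$ be the $\h$-valued chiral free boson, with $\phi(z)\phi(z')\sim-\log(z-z')$. The \emph{$W$-algebra} $W=\bigoplus_dW_d$ is the common kernel, in the Heisenberg vertex algebra, of the screening operators $\oint:\!e^{(\beta_i,\phi(z))}\!:dz$. Its central charge is
\[
c=\ell\left(1+h(h+1)(b+b^{-1})^2\right).
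\]
For irrational $b^2$ it is the quantum Drinfeld-Sokolov reduction of $\widehat\g$ at level $-h-b^{-2}$, see \cite{FF,AF}. We denote its fields by $Y(w,z)$.

The same definition makes sense for bounded operators. Let $\cH$ be the Fock space, $\Omega$ its vacuum, and $\cA(I)$ the von Neumann algebra of the current $\partial\phi$ on a bounded open interval $I$. In Section \ref{sec:cont} we construct $X_i(I)=\int_I:\!e^{(\beta_i,\phi(t))}\!:dt$ as positive self-adjoint operators, and set
\begin{equation}\label{eq:WI}
\cW(I):=\{A\in\cA(I)\mid A\text{ commutes with }X_1(I),\dots,X_\ell(I)\}.
\end{equation}
Corollary \ref{cor:net} characterizes these algebras without reference to screenings.

At the Poisson level, the passage from difference to differential operators is a matter of Taylor expansion, and it has been studied from \cite{FT} up to the recent paper \cite{CS}. This argument does not survive quantization. The right-hand side of \eqref{eq:lattice} does not shrink with the spacing, so the lattice field is never close to a smooth one. Rigorous continuum limits of Virasoro generators are known for a different discretization, that of Koo and Saleur \cite{KS}, in free fermion models \cite{OS}. We know of no such result for the algebra $\cL$, even for $\mathfrak{sl}_2$.

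The closest earlier work is in the physics literature. The idea that the lattice Virasoro algebra is obtained by sampling a continuous exchange algebra goes back to Babelon \cite{Ba}, building on Gervais and Neveu \cite{GN}. See \cite{MS} for the classical picture. Teschner \cite{Te} used, in a treatment he describes as somewhat formal, the positivity of $X(I)$ for $2b^2<1$, the Weyl relations between screening charges of adjacent intervals, and the quantum dilogarithm. Positivity in higher rank is observed in \cite{CGT}. We take these ideas as our starting point. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there is an injective $*$-homomorphism $\iota_\epsilon$ from $\cL$ to the bounded operators on $\cH$, normal on each $\cL(n,n')$, with the following properties.
\begin{enumerate}
\item[1.] It maps $\cL(n,n')$ into $\cW((\epsilon n,\epsilon n'))$ and turns $\tau$ into the translation by $\epsilon$. The state $\omega(A):=\langle\Omega,\iota_\epsilon(A)\Omega\rangle$ on $\cL$ does not depend on $\epsilon$.
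\item[2.] If the endpoints of $I$ lie in $\epsilon\Z$, then the subalgebras of $\cW(I)$ obtained in this way from the spacings $\epsilon,\epsilon/2,\epsilon/4,\dots$ increase, and their union is weakly dense in $\cW(I)$.
\item[3.] There are linear maps $\sigma_d\colon\cL\to W_d$ such that $(\sigma_0,\dots,\sigma_d)$ maps $\cL$ onto $W_0\oplus\dots\oplus W_d$ for every $d$, and
\[
\omega(\tau^{n_1}A_1\cdots\tau^{n_k}A_k)=\sum_{d_1,\dots,d_k}\big\langle Y(\sigma_{d_1}A_1,n_1)\cdots Y(\sigma_{d_k}A_k,n_k)\big\rangle
\]
for any $A_j\in\cL$ and all sufficiently distant integers $n_j$. The series converges absolutely.
\item[4.] For every $w\in W_d$ there is $\widehat w\in\cL$ such that, for all $w_j\in W_{d_j}$ and distinct real $t_j$,
\[
\lim_{\epsilon\to0}\epsilon^{-d_1-\dots-d_k}\,\omega\big(\tau^{\lfloor t_1/\epsilon\rfloor}\widehat w_1\cdots\tau^{\lfloor t_k/\epsilon\rfloor}\widehat w_k\big)=\big\langle Y(w_1,t_1)\cdots Y(w_k,t_k)\big\rangle .
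\]
\end{enumerate}
\end{theorem}

Thus the lattice algebra is a subalgebra of the continuous one, with no error terms and no expansion in $b$.

In rank one the lattice variables are simply the operators $X(J)$ for consecutive intervals $J$. In higher rank this fails, because screenings of different colors live on the same interval and do not satisfy Weyl relations. The main step of the proof is to factor the tuple $(X_1(I),\dots,X_\ell(I))$ into quantum Lusztig coordinates. To do so we put the colors on finely interlaced sets and pass to the limit. Section \ref{sec:lattice} shows that such a factorization survives limits. Section \ref{sec:cont} constructs the screening charges and shows that the limit exists. Section \ref{sec:connection} combines the two and proves the theorem.

We do not treat $b^2\ge1/2$, non-simply laced $\g$, or periodic lattices. The state $\omega$ comes from the Fock vacuum, and we do not claim that it is the ground state of a local lattice Hamiltonian.

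\section{A quantization of the lattice bracket: Weyl systems}\label{sec:lattice}

\subsection{Weyl systems and lattice $W$-algebras}
A relation $[\xi,\eta]=\ii c$ between self-adjoint operators always means $e^{\ii s\xi}\eta e^{-\ii s\xi}=\eta-sc$ for all real $s$. Sums of positive operators are form sums. To commute with a self-adjoint operator means to commute with its spectral projections.

Let $\bj=(j_1,\dots,j_k)$ be a word in the letters $1,\dots,\ell$, and put
\[
c_{rr'}:=\pi b^2\sgn(r'-r)(\alpha_{j_r},\alpha_{j_{r'}}).
\]
Note that $|c_{rr'}|<\pi$.

\begin{definition}
A \emph{Weyl system of type $\bj$} is a tuple of operators $y_r=e^{\xi_r}$, where the $\xi_r$ are self-adjoint and $[\xi_r,\xi_{r'}]=\ii c_{rr'}$. Its \emph{charges} are $\Sigma_i:=\sum_{j_r=i}y_r$. A \emph{gauge transformation} is a substitution $\xi_r\mapsto\xi_r+(\beta_{j_r},\lambda)$ with $\lambda\in\h$. A real linear combination $x\cdot\xi$ is \emph{neutral} if it is gauge invariant.
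\end{definition}

Let $\cS$ be the space of vectors $\psi$ for which $x\mapsto e^{\ii x\cdot\xi}\psi$ extends to an entire function on $\CC^k$. It contains all Gaussian averages of the vectors $e^{\ii x\cdot\xi}\psi$, so it is dense, and it is preserved by $e^{x\cdot\xi}$ for all complex $x$. In particular, the charges are densely defined and act on $\cS$ as algebraic sums. For real $x$, the space $\cS$ is a core for $e^{x\cdot\xi}$. Indeed, the orthogonal complement of $(1+e^{x\cdot\xi})\cS$ is invariant under $e^{\ii sx\cdot\xi}$, hence under $(1+e^{x\cdot\xi})^{-1}$, hence is orthogonal to $\cS$.

Relations \eqref{eq:lattice} on $N$ sites define a Weyl system of type $\bc^N$, where $\bc:=(1,\dots,\ell)$.

\begin{proposition}\label{prop:factor}
If $\bj=\bc^N$ and $h$ divides $N$, then the matrix $(c_{rr'})$ is invertible.
\end{proposition}
\begin{proof}
Let $x$ be in its kernel and put $\lambda_r:=\sum_{r'>r}x_{r'}\alpha_{j_{r'}}-\sum_{r'\le r}x_{r'}\alpha_{j_{r'}}$. Then $\lambda_{r-1}-\lambda_r=2x_r\alpha_{j_r}$ and $(\lambda_{r-1}+\lambda_r,\alpha_{j_r})=0$. So $\lambda_r$ is the reflection of $\lambda_{r-1}$ in $\alpha_{j_r}$. A Coxeter element has order $h$, so $\lambda_k=\lambda_0$. But $\lambda_k=-\lambda_0$ by definition. Hence all $\lambda_r$ vanish, and $x=0$.
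\end{proof}

By the Stone-von Neumann theorem, such a system generates a type I factor, and the gauge invariant part of that factor is generated by the neutral combinations. Variables outside a given run of sites act on that run by gauge transformations. Hence $\cL(n,n')$ grows with the segment $(n,n')$, as Definition \ref{def:lattice} presupposes.

\begin{remark}\label{rem:classical}
Here is the relation with \cite{IM}, which is not needed for the proofs. Let $\g=\mathfrak{sl}_m$, let $\mathcal T$ be the shift of sequences, and put $\Delta:=\mathcal T-1$. Factor a difference operator as $D_m\cdots D_1$, with $D_j=-e^{A^j}+e^{B^j}\mathcal T$. The bracket of \cite{IM} is multiplicative, and on each factor it reads $\{A_n,B_n\}=\frac12$, $\{A_n,B_{n-1}\}=-\frac12$. Up to left and right multiplication by sequences, the product equals $\Delta y_{m-1}^{-1}\Delta\cdots y_1^{-1}\Delta$, where
\[
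r_{j,n}:=\log(y_{j,n+1}/y_{j,n})=A^{j+1}_n-B^{j+1}_n-A^j_{n+1}+B^j_n .
\]
The non-zero brackets are $\{r_{j,n},r_{j,n+1}\}=\{r_{j,n},r_{j+1,n-1}\}=-1$ and $\{r_{j,n},r_{j+1,n}\}=1$. The same brackets follow from \eqref{eq:lattice} with $\ii\pi b^2$ replaced by $-\frac12$. The vertices of the associated polygon are the first columns of the partial products of the matrices $1+y_{j,n}E_{j+1,j}$. Gauge transformations and the Hamiltonian flows of the charges move this polygon by upper triangular projective maps. So its projective invariants satisfy the classical version of the conditions in Definition \ref{def:lattice}.
\end{remark}

\subsection{Changing the word}
Let $\hbar:=2\pi b^2\in(0,\pi)$. We use the basic property of the quantum dilogarithm \cite{Wo}: there is a continuous function $F\colon\RR\to\CC$ with $|F|=1$ such that
\begin{equation}\label{eq:dilog}
e^{\xi}+e^{\xi+u}=F(u)^{\pm1}e^\xi F(u)^{\mp1}\qquad\text{whenever }[\xi,u]=\pm\ii\hbar .
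\end{equation}
A \emph{braid move} replaces $(i,j)$ by $(j,i)$ if $(\alpha_i,\alpha_j)=0$, or $(i,j,i)$ by $(j,i,j)$ if $(\alpha_i,\alpha_j)=-1$. A \emph{contraction} replaces $(i,i)$ by $(i)$. The next statement is the familiar quantum form of Lusztig's transition maps, cf.\ \cite{Be,Ip}.

\begin{proposition}\label{prop:moves}
Let $y$ be a Weyl system of type $\bj$, and let $\bj'$ be obtained from $\bj$ by braid moves and contractions. Then there is a Weyl system $y'$ of type $\bj'$ with the same charges. It has the form $\xi'_r=U\eta_rU^*$, where the $\eta_r$ are linear combinations of the $\xi$'s and the unitary $U$ is a product of functions of neutral combinations. The construction commutes with gauge transformations and does not affect variables outside the subwords that are changed. If only braid moves are used, then $y$ and $y'$ generate the same von Neumann algebra.
\end{proposition}
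\begin{proof}
It suffices to treat one move. For orthogonal roots, exchange the two variables.

For a contraction of variables $(\xi,\zeta)$, put $u:=\zeta-\xi$. It is neutral, commutes with all the other variables, and $[\xi,u]=\ii\hbar$. Delete $\zeta$ and conjugate by $F(u)$. By \eqref{eq:dilog}, $e^\xi$ becomes $e^\xi+e^\zeta$.

For variables $(\xi,\eta,\zeta)$ with letters $(i,j,i)$, again put $u:=\zeta-\xi$. Then $[\xi,u]=\ii\hbar$, $[\eta,u]=-\ii\hbar$, and $u$ commutes with the remaining variables. The triple $(\eta+u,\xi,\eta)$ satisfies the relations for $(j,i,j)$. Conjugate it by $F(u)$. By \eqref{eq:dilog}, $e^\xi$ becomes $e^\xi+e^\zeta$, while $e^{\eta+u}+e^\eta$ becomes $e^\eta$. So the charges are preserved. Finally, $u$ is also the difference of the outer variables of the new triple, so the move is invertible.
\end{proof}

Fix a reduced word $\bw$ for the longest element of the Weyl group, and let $\nu$ be its length. We will use two facts about words. First, any word that contains $\bw$ as a subword can be turned into $\bw$ by braid moves and contractions. This follows from Tits' word theorem, because the moves preserve the Demazure product. Second, $\bw\bw$ and $\bc^h$ are related by braid moves \cite{BS}.

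\subsection{Recovering a Weyl system from its charges}
The following is an operator version of Feigin's conjecture, and its algebraic core is Berenstein's argument \cite{Be}. Related von Neumann algebras are studied in \cite{DSSV,DJM}.

\begin{proposition}\label{prop:generate}
A Weyl system whose type is a reduced word generates the same von Neumann algebra as its charges. Two such systems of the same type with the same charges coincide.
\end{proposition}
\begin{proof}
Let a bounded operator $A$ commute with the charges. Let $\cR$ be the set of Laurent polynomials $P$ in the $y_r$ such that $\langle P^*\psi',A\psi\rangle=\langle\psi',AP\psi\rangle$ for all $\psi,\psi'\in\cS$. Since $\cS$ is invariant, $\cR$ is an algebra. It contains the charges, and it contains the inverse of each of its monomials. We claim that $y_1^{n}\in\cR$ for some $n>0$. As $\cS$ is a core for $y_1^n$, it then follows that $A$ commutes with $y_1$. So $\Sigma_{j_1}-y_1\in\cR$, and we can repeat the argument for the reduced word $(j_2,\dots,j_k)$.

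To prove the claim, let $\mathcal O$ be the graded dual of Lusztig's $\Z[v^{\pm1}]$-form of $U_v(\mathfrak n_-)$. Put $v=e^{-\ii\pi b^2}$. By \cite[Corollary 0.2]{Be}, for suitable integers $e(\mathbf n)$ the map
\[
\Psi(x):=\sum_{\mathbf n}v^{e(\mathbf n)}\,x\big(F_{j_1}^{(n_1)}\cdots F_{j_k}^{(n_k)}\big)\,y_1^{n_1}\cdots y_k^{n_k}
\]
is an algebra homomorphism on $\mathcal O$. It sends the generators of degree one to the charges. The algebra $\mathcal O$ is generated by the dual root vectors, and in the simply laced case each non-simple dual root vector is a $v$-commutator of two lower ones divided by $1-v^2$, see \cite[Sections 2 and 4]{BKM}. Since $v^2\neq1$, we get $\Psi(\mathcal O)\subset\cR$.

Now take the irreducible module with highest weight $\rho$ and highest vector $e_\rho$. Put $n_r:=(s_{j_{r+1}}\cdots s_{j_k}\rho,\alpha_{j_r})>0$, where the $s_j$ are the simple reflections. The extremal vector $F_{j_1}^{(n_1)}\cdots F_{j_k}^{(n_k)}e_\rho$ spans its weight space in the integral form. No other exponents give a non-zero vector of that weight. Indeed, the first exponent is at most $n_1$, the length of the root string. It is at least $n_1$, since all weights produced by the remaining factors are $\ge s_{j_2}\cdots s_{j_k}\rho$. The other exponents are treated by induction.

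Let $x\in\mathcal O$ be the matrix coefficient between $e_\rho$ and this extremal vector, and let $x':=x(F_{j_1}^{(n_1)}\,\cdot\,)$. Up to powers of $v$, we have $\Psi(x)=y_1^{n_1}y_2^{n_2}\cdots y_k^{n_k}$ and $\Psi(x')=y_2^{n_2}\cdots y_k^{n_k}$. So $y_1^{n_1}\in\cR$, as claimed.

For the second statement, apply the first one to the direct sum of the two systems and to the operator $A$ that exchanges the summands.
\end{proof}

\subsection{Limits of Weyl systems}
Lusztig \cite{Lu} showed that the totally non-negative part of a unipotent group is closed. Its boundary consists of smaller cells, and a product of sufficiently many elements involving all the simple roots lies in the big cell. We need a quantum analog of these facts. We call a positive operator \emph{non-singular} if its kernel is zero.

\begin{proposition}\label{prop:closed}
Let $y^{(n)}$ be Weyl systems on $\cH$ of type $\bw^\nu$, viewed as $\nu$ blocks of type $\bw$. Assume that the charges of each block, and the total charges, converge in the strong resolvent sense to non-singular positive self-adjoint operators. Then the limits of the total charges are the charges of a Weyl system of type $\bw$ on $\cH$.
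\end{proposition}
\begin{proof}
Let $\cU$ be a free ultrafilter and $\cH^\cU\supset\cH$ the ultrapower. For each position $r$, the formula $\pi_r(G):=(G(\xi_r^{(n)}))_n$ defines a representation of $C[-\infty,\infty]$ on $\cH^\cU$. Let $P_r^-,P_r^0,P_r^+$ be its spectral projections for the sets $\{-\infty\}$, $\RR$, $\{+\infty\}$.

\smallskip
\emph{Step 1: sectors.} Let $G_1'\in C_c^\infty(\RR)$, and let $G_2$ be Lipschitz and constant near $\pm\infty$. We have $\|[e^{\ii s\xi^{(n)}_{r'}},G_2(\xi^{(n)}_r)]\|\le\pi|s|\operatorname{Lip}G_2$. Expanding $G_1'$ in a Fourier integral gives
\[
\|[\pi_{r'}(G_1),\pi_r(G_2)]\|\le C(G_1)\operatorname{Lip}G_2 .
\]
Replace $G_2(x)$ by $G_2(x/R)$ and let $R\to\infty$. We find that $P_r^-,P_r^0,P_r^+$ commute with all the $\pi_{r'}$, and hence with each other. For a set $S$ of positions, let $\cK_S$ be the range of $\prod_{r\in S}P_r^0\prod_{r\notin S}P_r^-$. On $\cK_S$ the representations $\pi_r$ with $r\in S$ define self-adjoint operators $\xi_r$. The unitary $e^{\ii s\xi_r}$ agrees with $(e^{\ii s\xi_r^{(n)}})_n$ on the dense set of vectors $\pi_r(G)\psi$, $G\in C_c(\RR)$. So these operators form a Weyl system, whose type is the subword indexed by $S$.

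\smallskip
\emph{Step 2: sums.} For a set $T$ of positions put $R_T:=\big((1+\sum_{r\in T}y_r^{(n)})^{-1}\big)_n$. We claim that
\begin{equation}\label{eq:res}
R_T\psi=\Big(1+\sum_{r\in T\cap S}y_r\Big)^{-1}\psi\qquad\text{for }\psi=(\psi_n)\in\cK_S .
\end{equation}
The $n$-th component of $R_T\psi$ minimizes $\cE_n(\chi):=\|\chi-\psi_n\|^2+\sum_{r\in T}\|(y_r^{(n)})^{1/2}\chi\|^2$. On $\cH^\cU$ put
\[
\cE(\chi):=\|\chi-\psi\|^2+\sum_{r\in T}\sup_R\big\langle\chi,\pi_r(\min(e^x,R))\chi\big\rangle .
\]
The unique minimizer of $\cE$ is the right-hand side of \eqref{eq:res}. Denote it by $\chi=(\chi_n)$. Truncation shows that $\cE(R_T\psi)\le\lim_\cU\min\cE_n$. So it suffices to prove $\lim_\cU\min\cE_n\le\cE(\chi)$.

Let $G(x):=(1+e^{x-R})^{-1}$ and $C_n:=G(\xi_1^{(n)})G(\xi^{(n)}_2)\cdots$. The function $G$ is holomorphic and bounded by $1$ for $|\im x|\le\pi/2$. Hence
\[
(y_r^{(n)})^{1/2}C_n=\prod_{r'<r}G\big(\xi_{r'}^{(n)}+\tfrac\ii2c_{rr'}\big)\cdot e^{\xi_r^{(n)}/2}G(\xi_r^{(n)})\cdot\prod_{r'>r}G(\xi_{r'}^{(n)}).
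\]
Every factor on the right comes from $C[-\infty,\infty]$, so the product passes to the ultrapower. On $\cK_S$ it vanishes if $r\notin S$. If $r\in T\cap S$, it sends $\chi$ to $\prod_{r'\in S}G(\xi_{r'}+\frac\ii2c_{rr'})\,y_r^{1/2}\chi$, which tends to $y_r^{1/2}\chi$ as $R\to\infty$. Likewise $(C_n\chi_n)_n\to\chi$. Thus $\lim_\cU\cE_n(C_n\chi_n)\to\cE(\chi)$, and \eqref{eq:res} follows.

\smallskip
\emph{Step 3: the sectors that meet $\cH$.} Let $T$ be the set of positions of a given letter in a given block. By assumption, $R_T$ preserves $\cH$ and has neither eigenvalue $0$ nor eigenvalue $1$ there. For $r\in T$ we have $0\le R_T\le\pi_r((1+e^x)^{-1})$, so $R_TP_r^+=0$, and therefore $P_r^+\cH=0$. If $T\cap S=\emptyset$, then $R_T=1$ on $\cK_S$, so $\cK_S\perp\cH$.

Hence $\cH$ lies in the sum $\cK$ of those $\cK_S$ for which $S$ contains every letter in every block. Each such subword contains $\bw$. Applying Proposition \ref{prop:moves} on each summand, we get a Weyl system of type $\bw$ on $\cK$. By \eqref{eq:res}, its charges are reduced by $\cH$ and restrict there to the given limits. By Proposition \ref{prop:generate}, the projection onto $\cH$ commutes with the system itself, and we can restrict the system to $\cH$.
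\end{proof}

\section{The continuous $W$-algebra: screening charges as self-adjoint operators}\label{sec:cont}

\subsection{The free boson}
Let $K:=L^2(\RR_+,dx/x)\otimes\h_\CC$, and let $\cH$ be its symmetric Fock space. Inner products are antilinear in the first argument. The exponential vectors satisfy $\langle\ev(u),\ev(u')\rangle=e^{\langle u,u'\rangle}$, and $\Omega=\ev(0)$. We write $\Phi(u)$ for the sum of the creation and annihilation operators of $u$, and $\sD(u)$ for the unitary
\[
\sD(u)\ev(u')=e^{-\|u\|^2/2-\langle u,u'\rangle}\ev(u+u').
\]

The field $\phi$ is infrared divergent, so we measure it relative to a \emph{reference density}. This is a real function $\mu\in C_c^\infty(\RR)$ with $\int\mu=1$, always supported strictly to the left of the intervals under consideration. For $\im z>0$ put $\kappa_z(x):=e^{\ii xz}-\int e^{\ii xt}\mu(t)\,dt$. Frullani's integral gives
\begin{equation}\label{eq:kernel}
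\langle\kappa_z,\kappa_{z'}\rangle=-\log\ii(\bar z-z')+M(\bar z)+M(z'),
\end{equation}
where $M(z)$ is $\int\mu(t)\log(z-t)\,dt$ plus a real constant. For $f\in C_c^\infty(\RR,\h)$ let $\phi(f):=\Phi(\int f(t)\kappa_t\,dt)$. To the right of the support of $\mu$ we have
\begin{equation}\label{eq:ccr}
[\phi(f),\phi(f')]=\ii\pi\iint(f(t),f'(t'))\sgn(t'-t)\,dt\,dt' .
\end{equation}
Let $\cF(I)$ be the von Neumann algebra generated by the Weyl operators $e^{\ii\phi(f)}$ with $f$ supported in $I$. Those with $\int f=0$ do not depend on $\mu$, and they generate $\cA(I)$. By \eqref{eq:ccr}, $\cA(I)$ commutes with $\cF(I')$ when $I$ and $I'$ are disjoint.

For $g\in C_c^\infty(\RR,\h)$, conjugation by $e^{-\ii\phi(g')/2\pi}$ acts as
\[
\sh_g\colon\phi(t)\mapsto\phi(t)+\tilde g(t),\qquad\tilde g:=g-\textstyle\int g\mu .
\]
We use the following standard properties of the current algebra, see \cite{BSM}. An operator fixed by all $\sh_g$ is a scalar. The vacuum is cyclic for each $\cA(I)$. Finally, Haag duality holds on the line:
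\begin{equation}\label{eq:haag}
A\in\cA(I)\iff\sh_g(A)=A\text{ for all $g$ that are constant on }I .
\end{equation}

An element $\chi\in\mathrm{PSL}(2,\RR)$ acts unitarily on $K$ by $\kappa_z-\kappa_{z'}\mapsto\kappa_{\chi z}-\kappa_{\chi z'}$. Let $\Gamma(\chi)$ be the second quantization of this action. Translations act by $e^{\ii tH}$, with $H\ge0$.

Let $K_0$ be the dense subspace of those $u\in K$ for which the $\h_\CC$-valued function $\langle u,\kappa_z\rangle$ extends continuously to the closed half-plane, including $\infty$. Let $\cD$ be the span of the vectors $\ev(u)$, $u\in K_0$. It is invariant under all $\Gamma(\chi)$, and under $\sD(u)$ for $u\in K_0$.

\subsection{Construction of the screening charges}
Fix $i$ and write $\beta=\beta_i$, so that $(\beta,\beta)=\gamma$. Define a linear map $v\mapsto v(z)$ on $\cD$ by $\ev(u)\mapsto\ev(u+\beta\kappa_z)$. It is the creation half of the vertex operator.

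\begin{lemma}\label{lem:compact}
For $v\in\cD$, the operators $\cH\to L^2(I)$ given by $\psi\mapsto\langle v(t+\ii\delta),\psi\rangle$ converge in norm, as $\delta\to0$, to a compact operator $T_v$. Almost everywhere, $T_v\psi$ is the non-tangential boundary value of $\langle v(z),\psi\rangle$.
\end{lemma}
\begin{proof}
We may assume $v=\ev(u)$. Call these operators $T^\delta$. They are Hilbert-Schmidt. By \eqref{eq:kernel}, the integral kernel of $T^\delta(T^{\delta'})^*$ is $(\delta+\delta'+\ii(t-t'))^{-\gamma}$ times a function that is continuous up to $\delta=\delta'=0$. Since $\gamma<1$, Schur's test shows that $T^\delta(T^{\delta'})^*$ has a norm limit as $\delta,\delta'\to0$. So $T^\delta$ is Cauchy in norm. In particular $\langle\psi,v(z)\rangle$ is locally of Hardy class $H^2$, which gives the last statement.
\end{proof}

Let $f\ge0$ be a bounded measurable function of compact support, not almost everywhere zero. Define
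\begin{equation}\label{eq:form}
\fq_f(\psi):=\sup\sum_j\int f(t)\,e^{\gamma M(t)}\,|T_{v_j}\psi(t)|^2\,dt\in[0,\infty],
\end{equation}
where the supremum is over finite orthonormal families $v_j\in\cD$. The weight can also be written as
\begin{equation}\label{eq:weight}
e^{\gamma M(t)}=\lim_{z\to t}(2\im z)^{\gamma/2}e^{\|\beta\kappa_z\|^2/2}.
\end{equation}
The function $\sum_j|T_{v_j}\psi|^2$ depends only on the span of the $v_j$, and increases with that span. So $\fq_f$ is a directed supremum of bounded positive forms, and hence is a closed form.

We have $T_v\ev(u)=e^{\langle\beta\kappa_t,u\rangle}\langle v,\ev(u)\rangle$. Therefore the domain of $\fq_f$ contains $\cD$, and for every $\psi$ in that domain
\begin{equation}\label{eq:pair}
\fq_f(\ev(u),\psi)=\int f(t)\,e^{\gamma M(t)+\langle u,\beta\kappa_t\rangle}\,T_{\ev(u)}\psi(t)\,dt .
\end{equation}
Let $X_i(f)$ be the self-adjoint operator of the form $\fq_f$, and put $X_i(I):=X_i(1_I)$. This completes the definition \eqref{eq:WI}. We take the largest natural form domain because it makes the charges additive.

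\begin{proposition}\label{prop:X}
The operators $X_i(f)$ have the following properties.
\begin{enumerate}
\item[1.] $X_i(f+f')=X_i(f)+X_i(f')$.
\item[2.] $\sh_g(X_i(f))=X_i(fe^{(\beta_i,\tilde g)})$, and $X_i(f)$ is non-singular.
\item[3.] If $0\le f_n\le C1_I$ and $f_n\to1_I$ weakly, then $X_i(f_n)\to X_i(I)$ in the strong resolvent sense.
\item[4.] The vacuum is in the domain of $\log X_i(I)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first statement holds because directed suprema are additive.

For the second, a computation on exponential vectors gives
\[
T_v\sD(u)\psi=e^{\langle\beta\kappa_t,u\rangle}T_{\sD(-u)v}\psi,\qquad u\in K_0 .
\]
So conjugating $X_i(f)$ by $\sD(u)^*$ multiplies $f$ by $e^{2\re\langle\beta\kappa_t,u\rangle}$. The same conjugation adds $2\re\langle\beta\kappa_t,u\rangle$ to $(\beta,\phi(t))$, and the formula follows. It shows that the projection onto $\ker X_i(f)$ is fixed by all $\sh_g$. That projection is then $0$, since $\fq_f(\Omega)>0$.

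For the third, we use Mosco's criterion \cite{Mo}. It suffices to check that $\fq_{f_n}(\psi)\to\fq_{1_I}(\psi)$ whenever $\fq_{1_I}(\psi)<\infty$, and that $\liminf\fq_{f_n}(\psi_n)\ge\fq_{1_I}(\psi)$ whenever $\psi_n\to\psi$ weakly. If $\fq_{1_I}(\psi)<\infty$, the functions $e^{\gamma M}\sum_j|T_{v_j}\psi|^2$ increase to a limit $\varrho$ in $L^1(I)$. Then $\fq_{f_n}(\psi)=\int f_n\varrho\to\int_I\varrho$, which is the first condition. If $\psi_n\to\psi$ weakly, then $T_v\psi_n\to T_v\psi$ in norm by Lemma \ref{lem:compact}. So each finite sum in \eqref{eq:form} converges, which gives the second condition.

For the fourth, fix $z_0$ in the half-disc with diameter $I$. The holomorphic function $G(z):=\langle\psi,\ev(\beta\kappa_z-\beta\kappa_{z_0})\rangle$ satisfies $G(z_0)=\langle\psi,\Omega\rangle$. Its $L^2$ norm on $I$ is at most $C\fq_{1_I}(\psi)^{1/2}$. Its $L^2$ norm on the arc is at most $C\|\psi\|$, since $|G(z)|\le C\|\psi\|(\im z)^{-\gamma/2}$. Harmonic measure from $z_0$ has bounded density. Let $\theta\in(0,1)$ be the mass it gives to $I$. Subharmonicity of $\log|G(\cdot+\ii\delta)|$ and Jensen's inequality give, as $\delta\to0$,
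\[
|\langle\psi,\Omega\rangle|\le C\,\fq_{1_I}(\psi)^{\theta/2}\|\psi\|^{1-\theta}.
\]
Taking for $\psi$ the component of $\Omega$ in the spectral subspace $X_i(I)\le\lambda$, we get $\|\psi\|\le C\lambda^{\theta/2}$. This controls the logarithm near zero. Near infinity it is controlled by $\fq_{1_I}(\Omega)<\infty$.
\end{proof}

Fix $\eta\in C_c^\infty(0,1)$ with integral $1$. Let $\eta_I$ be its affine transport to $I$, also with integral $1$. We say that a non-singular positive operator $Y$ has \emph{weight $\beta$ on $I$} if $\sh_g(Y)=e^{(\beta,\tilde g|_I)}Y$ for all $g$ constant on $I$. Thus $X_i(I)$ has weight $\beta_i$ on $I$.

\begin{lemma}\label{lem:local}
If $Y$ has weight $\beta$ on $I$, then $Y^{\ii s}e^{-\ii s\phi(\beta\eta_I)}\in\cA(I)$. If moreover $Y'$ has weight $\beta'$ on an interval to the right of $I$, then $[\log Y,\log Y']=\ii\pi(\beta,\beta')$.
\end{lemma}
\begin{proof}
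The first statement is \eqref{eq:haag}. The factor from $\cA(I)$ commutes with $\cF(I')$ for $I'$ disjoint from $I$, and vice versa. So the second statement reduces to \eqref{eq:ccr}.
\end{proof}

Together with additivity, this shows that $\cW(I)$ increases with $I$.

Next we determine how $X_i$ depends on $\mu$ and on the coordinate. Call two reference densities \emph{orthogonal} if $\iint\mu(t)\mu'(t')\sgn(t-t')\,dt\,dt'=0$. Any two are orthogonal to a common third one. Indeed, $\sgn*\mu$ and $\sgn*\mu'$ both go from $-1$ to $1$, so no linear combination of them is the constant $1$.

Suppose $\chi\in\mathrm{PSL}(2,\RR)$ has no pole on $\bar I$. Choose $g$ equal to $Q\log\chi'$ near $\bar I$, and put $\Theta_\chi:=\Ad\Gamma(\chi)\circ\sh_g$. This is an isomorphism $\cA(I)\to\cA(\chi I)$, given by $\phi(t)\mapsto\phi(\chi t)+Q\log\chi'(t)$.

\begin{proposition}\label{prop:cov}
\begin{enumerate}
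\item[1.] Replacing $\mu$ by an orthogonal density adds to $(\beta_i,\phi(t))$ an operator $Z_i$, and multiplies $X_i(f)$ by $e^{Z_i}$. The $Z_i$ commute with each other and with $\cF(I)$. Hence $\cW(I)$ and the unitaries $X_i(I)^{\ii s}e^{-\ii s\phi(\beta_i\eta_I)}$ do not depend on $\mu$.
\item[2.] Let $f$ be supported in $\bar I$, and let $\chi$ have no pole on a closed interval containing $I$ and the support of $\mu$. Then $\Ad\Gamma(\chi)$ sends $X_i(f)$ to $X_i\big((f\,\chi'^{-1-b^2})\circ\chi^{-1}\big)$, taken with the reference density $\chi_*\mu$.
\item[3.] $\Theta_\chi(\cW(I))=\cW(\chi I)$ whenever $\chi$ has no pole on $\bar I$.
\end{enumerate}
\end{proposition}
\begin{proof}
Mark the new objects by primes. We have $\beta\kappa'_z=\beta\kappa_z+2u$ for a vector $u\in K_0$ independent of $z$. Put $Z_i:=2\Phi(u)$. Orthogonality says that $Z_i$ commutes with $\phi(t)$, $t\in I$. By Proposition \ref{prop:X}, it then commutes with $X_i(f)$ and $X'_i(f)$. A computation on exponential vectors gives
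\[
T_v\,e^{\Phi(u)}\psi=e^{\|u\|^2+\langle\beta\kappa_t,u\rangle}\,T'_{\sD(-u)v}\psi
\]
for $\psi$ in the domain of $e^{\Phi(u)}$. By \eqref{eq:weight}, the squared modulus of the scalar factor is $e^{\gamma(M'-M)}$. So $\fq_f(e^{Z_i/2}\psi)=\fq'_f(\psi)$. Restricting to the spectral subspaces on which $Z_i$ is bounded, we get $X_i'(f)=e^{Z_i}X_i(f)$.

For the second statement, $\chi$ sends $\kappa_z$ to the vector $\kappa_{\chi z}$ for the density $\chi_*\mu$. It preserves $\cD$ and non-tangential limits. By \eqref{eq:weight}, the new weight at $\chi t$ is $\chi'(t)^{b^2}$ times the old weight at $t$. It remains to change variables in \eqref{eq:form}.

For the third, choose $\mu$ close to $I$. Since $(\beta_i,Q)=1+b^2$, the shift $\sh_g$ cancels the power of $\chi'$. So $\Theta_\chi$ sends $X_i(I)$ to a constant multiple of $X_i(\chi I)$.
\end{proof}

\subsection{Relationship between local operators and fields}
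We realize the Heisenberg vertex algebra $V$ as the algebra of polynomial functions of an $\h_\CC$-valued power series $p(t)=\sum_{r\ge1}p_rt^r$, where $p_r$ has degree $r$. The field $Y(v,z)$ is the normally ordered value of $v$ on $\phi(z+t)-\phi(z)$. In these terms $W$ is the common kernel of the operators
\begin{equation}\label{eq:screen}
(S_iv)(p):=\Res_{\zeta=0}\,e^{(\beta_i,p(\zeta))}\,v\big(p-\beta_i\log(1-t/\zeta)\big)\,d\zeta .
\end{equation}
One reads off from \eqref{eq:screen} that $W_0=\CC$, $W_1=0$, and that $W$ contains the conformal vector $-\frac12(p_1,p_1)+2(Q,p_2)$. For $n=-1,0,1$, the operator $L_n$ is the derivation induced by $\delta p=t^{n+1}p'+(n+1)t^nQ$, taken modulo constants.

We now attach elements of $V$ to a local operator, in the spirit of \cite{FJ}. For $A\in\cA(I)$ define its \emph{symbol} $\sigma_A$ by
\begin{equation}\label{eq:symbol}
\langle\ev(u),A\,\ev(u')\rangle=e^{\langle u,u'\rangle}\sigma_A(p),\qquad p(t):=\langle u,\kappa_t\rangle+\langle\kappa_t,u'\rangle ,
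\end{equation}
where $u,u'\in K_0$. For $A=e^{\ii\phi(f)}$ this gives $\sigma_A(p)=\langle\Omega,A\Omega\rangle e^{\ii\int(f,p)}$. By linearity and weak continuity, $\sigma_A(p)$ depends only on $p|_I$ modulo constants, for every $A\in\cA(I)$. For the same reason,
\begin{equation}\label{eq:symcov}
\sigma_{\Theta_\chi A}(p)=\sigma_A(p\circ\chi+Q\log\chi').
\end{equation}
Every $p\in C^1(\bar I)$ occurs in \eqref{eq:symbol}, up to a constant: extend it with compact support and split it into positive and negative frequencies. Then $\bar u$ and $u'$ are bounded linear functions of $p$. So $\sigma_A$ is entire, and $|\sigma_A(p)|\le\|A\|\exp(C\|p\|_{C^1}^2)$. Let $\sigma_d(A)\in V_d$ be the part of degree $d$ of its Taylor series in the $p_r$. It is a normal linear function of $A$.

\begin{lemma}\label{lem:ope}
Let $A,A_1,\dots,A_k\in\cA(I)$. Then $\sum_d\sigma_d(A)$ converges to $\sigma_A$ uniformly on the set $|p_r|\le\delta^r$, for some $\delta>0$. If $\im z_1\le\dots\le\im z_k$ and $L:=\min_{j\ne l}|z_j-z_l|$ is large, then
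\begin{equation}\label{eq:ope}
\big\langle\Omega,A_1e^{\ii(z_2-z_1)H}A_2\cdots e^{\ii(z_k-z_{k-1})H}A_k\Omega\big\rangle=\sum_{d_1,\dots,d_k}\Big\langle\prod_jY(\sigma_{d_j}(A_j),z_j)\Big\rangle .
\end{equation}
The terms are bounded by $\prod_j\|A_j\|(C/L)^{d_j}$, where $C$ depends only on $I$ and $k$. If $\im z$ is large, then
\begin{equation}\label{eq:vector}
e^{\ii zH}A\Omega=\sum_dY(\sigma_d(A),z)\Omega,
\end{equation}
with convergence in norm.
\end{lemma}
\begin{proof}
Suppose an entire function is bounded by $\exp\sum_rC^r|p_r|^2$. Let $p^\bm$ be a monomial of degree $d$ in the components of the $p_r$. Apply Cauchy's estimate with radius $(m/C^r)^{1/2}$ for a variable of degree $r$ and exponent $m$. It bounds the coefficient of $p^\bm$ by $C_1^d/\sqrt{\bm!}$. This applies to $\sigma_A/\|A\|$. The number of monomials of degree $d$ grows at most exponentially, so the first statement follows.

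By Wick's theorem,
\[
\Big\langle\prod_jY\big(e^{\sum_r(\lambda_{jr},p_r)},z_j\big)\Big\rangle=\exp\sum_{j<l}\sum_{r,r'\ge1}C^{jl}_{rr'}(\lambda_{jr},\lambda_{lr'}),
\]
where $C_{rr'}^{jl}$ is the coefficient of $t^rt'^{r'}$ in $-\log(z_j-z_l+t-t')$. We have $|C^{jl}_{rr'}|\le(2/L)^{r+r'}$. The same Cauchy estimate, in the variables $L^{-r}\lambda_{jr}$, bounds the correlation function of monomials $p^{\bm_j}$ by $\prod_j\sqrt{\bm_j!}\,(C_2/L)^{d_j}$. The factorials cancel, and we obtain the stated bound.

Hence both sides of \eqref{eq:ope} are normal in each $A_j$. For $A_j=e^{\ii\phi(f_j)}$ both are equal to
\[
\prod_j\langle\Omega,A_j\Omega\rangle\,\exp\sum_{j<l}\iint(f_j(t),f_l(t'))\log(z_j-z_l+t-t')\,dt\,dt' .
\]
This proves \eqref{eq:ope}. The bound for $k=2$ at the points $\bar z,z$ gives norm convergence in \eqref{eq:vector}. For a Weyl operator $A$ both sides of \eqref{eq:vector} are the same multiple of the same exponential vector, and the general case follows as before.
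\end{proof}

\begin{proposition}\label{prop:inW}
If $A\in\cW(I)$, then $\sigma_d(A)\in W_d$ for all $d$.
\end{proposition}
\begin{proof}
Let $p$ be a polynomial and $\beta=\beta_i$. The function
\[
G(z):=e^{(\beta,p(z))}\,\sigma_A\big(p-\beta\log(z-t)\big)
\]
is holomorphic and single-valued on $\CC\setminus\bar I$. Take an interval $I'\supset\bar I$. Choose $u,u'\in K_0$ such that $\langle u,\kappa_t\rangle+\langle\kappa_t,u'\rangle$ equals $p(t)-\beta M(t)$ on $I'$, up to a constant. The operator $A$ commutes with $X_i(I')$, so
\[
\fq_{1_{I'}}(\ev(u),A\,\ev(u'))=\fq_{1_{I'}}(A^*\ev(u),\ev(u')).
\]
Evaluate both sides by \eqref{eq:pair}, \eqref{eq:symbol} and \eqref{eq:kernel}. The terms containing $M$ cancel. Up to a common non-zero factor, the two sides are the limits as $\delta\to0$ of $\int_{I'}G(t-\ii\delta)\,dt$ and $\int_{I'}G(t+\ii\delta)\,dt$. So the integral of $G$ around $\bar I$ vanishes.

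Now replace $p(t)$ by $p(\lambda t)$ with small $\lambda>0$, and integrate over $z=\zeta/\lambda$, $|\zeta|=1$. By Lemma \ref{lem:ope} we may expand $\sigma_A$, which gives $\sum_d\lambda^d(S_i\sigma_d(A))(p)=0$. Hence every coefficient vanishes.
\end{proof}

\section{Connection between the lattice and the continuous algebras}\label{sec:connection}

\subsection{Embedding the lattice algebra}

\begin{proposition}\label{prop:lusztig}
For each bounded interval $I$ there is a unique Weyl system $y(I)$ of type $\bw$ whose charges are $X_1(I),\dots,X_\ell(I)$. A variable of this system with letter $i$ has weight $\beta_i$ on $I$.
\end{proposition}
\begin{proof}
Cut $I$ into $\nu$ blocks. Cut each block into $n\ell$ equal subintervals, and color them cyclically by $1,\dots,\ell$. To a subinterval $J$ of color $i$ assign the operator $\ell X_i(J)$. By Lemma \ref{lem:local}, these operators form a Weyl system of type $(\bc^n)^\nu$. For $n\ge\nu$ the word $\bc^n$ contains $\bw$. So Proposition \ref{prop:moves} turns each block into a block of type $\bw$ with the same charges.

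The $i$-th charge of a block is $X_i(f_n)$, where $f_n$ is $\ell$ times the indicator function of the points of color $i$ in that block. As $n\to\infty$, $f_n$ tends weakly to the indicator function of the block. The same holds for the whole of $I$. By Proposition \ref{prop:X}, the assumptions of Proposition \ref{prop:closed} are satisfied, and existence follows. Uniqueness is Proposition \ref{prop:generate}.

If $g$ is constant on $I$, then $\sh_g(y(I))$ has the same charges as the gauge transform of $y(I)$ by $\tilde g|_I$. By uniqueness these two systems coincide, which is the last statement.
\end{proof}

Let $\cP$ be a partition of $I$ into finitely many intervals. By Lemma \ref{lem:local}, the systems $y(J)$, $J\in\cP$, written from left to right, form a Weyl system $y(\cP)$ of type $\bw^{|\cP|}$. Its charges are the $X_i(I)$. Let $\cM_\cP\subset\cF(I)$ be the von Neumann algebra that it generates.

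By Proposition \ref{prop:generate}, $\cM_\cP$ is also generated by the $X_i(J)$, $J\in\cP$. By additivity it therefore grows when $\cP$ is refined. The gauge transformations of $y(\cP)$ are given by the $\sh_g$ with $g$ constant on $I$. So \eqref{eq:haag} shows that
\[
\cW_\cP:=\cM_\cP\cap\cW(I)
\]
consists exactly of the gauge invariant elements of $\cM_\cP$ that commute with the charges.

We can now define $\iota_\epsilon$. Cut each interval $(\epsilon n,\epsilon n+\epsilon)$ into two halves. They carry a Weyl system of type $\bw\bw$. A fixed sequence of braid moves turns it into a system of type $\bc^h$, which we take as the variables of the $n$-th cell. These variables satisfy \eqref{eq:lattice}. By Propositions \ref{prop:factor} and \ref{prop:moves} we obtain a normal isomorphism
\begin{equation}\label{eq:iota}
\iota_\epsilon\colon\cL(n,n')\xrightarrow{\ \sim\ }\cW_\cP,
\end{equation}
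where $\cP$ is the partition of $(\epsilon n,\epsilon n')$ into intervals of length $\epsilon/2$.

By Proposition \ref{prop:cov} and uniqueness, passing to an orthogonal reference density multiplies every variable with letter $i$ by $e^{Z_i}$. Neutral combinations are not affected. So the maps \eqref{eq:iota} do not depend on $\mu$, and they fit together into an injective homomorphism on $\cL$. In the same way, for an affine map $\chi$, the system $\Gamma(\chi)y(\cP)\Gamma(\chi)^*$ is a gauge transform of $y(\chi\cP)$. Writing $A_\lambda$ for the image of an operator $A$ under the dilation $t\mapsto\lambda t$, we get
\begin{equation}\label{eq:affine}
\iota_\epsilon(\tau A)=e^{\ii\epsilon H}\iota_\epsilon(A)e^{-\ii\epsilon H},\qquad\iota_\epsilon(A)=\iota_1(A)_\epsilon .
\end{equation}

\subsection{Density of the lattice algebras}
Let $\cP_n$ be a sequence of partitions of $I$, each refining the previous one, with mesh tending to zero. The next statement is a non-commutative analog of the theorem that the Liouville measure determines the Gaussian free field \cite{BSS}.

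\begin{proposition}\label{prop:fielddense}
The algebras $\cM_{\cP_n}$ generate $\cF(I)$.
\end{proposition}
\begin{proof}
Fix $i$, write $\beta=\beta_i$, and put
\[
U_J(s):=\big(|J|^{-1-b^2}X_i(J)\big)^{\ii s},\qquad B_J(s):=U_J(s)e^{-\ii s\phi(\beta\eta_J)}\in\cA(J).
\]
By Proposition \ref{prop:cov}, affine maps permute the unitaries $B_J(s)$. By the last statement of Proposition \ref{prop:X}, we therefore have $\|(B_J(s)-1)\Omega\|\le C|s|$, with $C$ independent of $J$.

Let $f\in C_c^\infty(I,\RR)$ satisfy $C\|f\|_{L^1}<1$, and put $s_J:=\int_Jf$. For suitable phases $\zeta_n$,
\[
U_n:=\zeta_n\prod_{J\in\cP_n}U_J(s_J)=B_n\,e^{\ii\phi(\beta f_n)},\qquad B_n:=\prod_JB_J(s_J),\quad f_n:=\sum_Js_J\eta_J .
\]
Here $U_n\in\cM_{\cP_n}$ and $\|(B_n-1)\Omega\|\le C\|f\|_{L^1}$. The functions $f_n$ tend to $f$ weakly in $L^2(I)$. The map $f\mapsto\int f(t)\kappa_t\,dt$ is compact on $L^2(I)$, since the kernel \eqref{eq:kernel} is square integrable. So $e^{\ii\phi(\beta f_n)}\to e^{\ii\phi(\beta f)}$ strongly. Along a subsequence, $U_n$ thus tends weakly to $U=Be^{\ii\phi(\beta f)}$, with $B\ne0$.

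We show that $B$ is a scalar. If non-singular positive operators satisfy $e^{-a}X\le X'\le e^aX$, then $\|X^{\ii s}-X'^{\ii s}\|\le a|s|$. To see this, apply the bounded operator monotone function $\log\frac{x+\delta}{1+\delta x}$, which changes by at most $a$ when $x$ is multiplied by $e^a$, and let $\delta\to0$. By Proposition \ref{prop:X}, this applies to $\sh_g(X_i(J))$ and $e^{(\beta,\tilde g(t_J))}X_i(J)$, where $t_J\in J$, with $a=O(|J|)$. Summing over $J$, we get
\[
\big\|\sh_g(U_n)-e^{\ii\sum_Js_J(\beta,\tilde g(t_J))}U_n\big\|\to0 .
\]
So $\sh_g(U)=e^{\ii\int f(\beta,\tilde g)}U$. The operator $e^{\ii\phi(\beta f)}$ transforms in the same way. Hence $B$ is fixed by all $\sh_g$, and is a non-zero scalar.

Thus $e^{\ii\phi(\beta_if)}$ lies in the algebra generated by the $\cM_{\cP_n}$ for all small $f$. Taking powers and products, we get all the generators of $\cF(I)$.
\end{proof}

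The algebra $\cW(I)$ is the fixed point algebra of a non-compact group acting on $\cF(I)$, so density does not pass to it automatically. We use the averaging procedure familiar from dual actions on crossed products \cite{La}.

\begin{proposition}\label{prop:dense}
The union of the algebras $\cW_{\cP_n}$ is weakly dense in $\cW(I)$.
\end{proposition}
\begin{proof}
Let $\xi(I)$ be the logarithms of the system $y(I)$. The vector group $G:=\RR^\nu\times\h$ acts on $\cF(I)$: for $a=(s,\lambda)$, the automorphism $\theta_a$ is the gauge transformation by $\lambda$ followed by $\Ad e^{\ii s\cdot\xi(I)}$. This action preserves each $\cM_\cP$. By \eqref{eq:haag} and Proposition \ref{prop:generate}, its fixed point algebra is $\cW(I)$.

Let $\xi$ be the logarithms of $y(\cP_n)$. Reducing this system to type $\bw$ gives $y(I)$, by uniqueness. By Proposition \ref{prop:moves} there is therefore a gauge invariant unitary $U\in\cM_{\cP_n}$ such that the $U^*\xi_r(I)U$ are linear in $\xi$. The unitaries $U_x:=Ue^{\ii x\cdot\xi}U^*$ generate $\cM_{\cP_n}$ and satisfy
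\[
\theta_a(U_x)=e^{\ii\varpi(a,x)}U_x
\]
for a real bilinear form $\varpi$. So the kernel of the action on $\cM_{\cP_n}$ is a linear subspace of $G$. These kernels decrease, and we fix $n$ after they have stabilized. By Proposition \ref{prop:fielddense}, the stable kernel acts trivially on $\cF(I)$. Let $G'$ be a complement to it, and let $R$ be a space of vectors $x$ that $\varpi$ puts in duality with $G'$.

For $\varrho\in C_c^\infty(R)$ with $\int|\varrho|^2=1$, put $Z:=\int_R\varrho(x)U_x\,dx$. With the dual measure on $G'$, Plancherel's theorem gives, for every bounded operator $A$,
\begin{equation}\label{eq:planch}
\int_{G'}\theta_a(Z)^*A\,\theta_a(Z)\,da=\int_R|\varrho(x)|^2\,U_x^*AU_x\,dx .
\end{equation}
In particular, $\psi\mapsto(\theta_a(Z)\psi)_a$ is an isometry $\cH\to L^2(G',\cH)$. Hence
\[
E(A):=\int_{G'}\theta_a(Z^*AZ)\,da
\]
is a normal unital completely positive map from $\cF(I)$ to $\cW(I)$. It sends $\cM_{\cP_{n'}}$ to $\cW_{\cP_{n'}}$ for $n'\ge n$. By Proposition \ref{prop:fielddense}, its whole image lies in the weak closure of $\bigcup\cW_{\cP_{n'}}$. For $A\in\cW(I)$, the operator $E(A)$ is given by \eqref{eq:planch}. It tends weakly to $A$ as the support of $\varrho$ shrinks to the origin.
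\end{proof}

The same map $E$ shows that the algebras $\cW(I)$ are large.

\begin{proposition}\label{prop:cyclic}
The union of the spaces $\cW(I)\Omega$ over all bounded intervals is dense in $\cH$.
\end{proposition}
\begin{proof}
Let $I=(0,1)$, let $\mu$ be supported to the left of $-1$, and let $B\in\cA(I)$ be unitary. We first show that
\begin{equation}\label{eq:abelian}
[A,B_\lambda]\Omega\to0\quad\text{as }\lambda\to0,\qquad\text{for all }A\in\cF(I).
\end{equation}
Given $\delta>0$, choose $B'\in\cA((-1,0))$ with $\|(B-B')\Omega\|<\delta$. Then $\|(B_\lambda-B'_\lambda)\Omega\|<\delta$, and $B'_\lambda$ commutes with $\cF(I)$ for $\lambda\le1$. By Kaplansky's theorem there are $t>0$ and $A'\in\cF((t,1))$ with $\|A'\|\le\|A\|$ and $(1+\|B'\|)\|(A-A')\Omega\|<\delta$. For $\lambda<t$ the operator $A'$ commutes with $B_\lambda$, so
\[
\|[A,B_\lambda]\Omega\|\le\|(A-A')B_\lambda\Omega\|+\|(A-A')\Omega\|\le(2\|A\|+1)\delta .
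\]
This proves \eqref{eq:abelian}.

Take $E$ and $Z$ from the previous proof, and put $Z^a:=e^{-\ii s\cdot\xi(I)}\theta_a(Z)\in\cF(I)$ for $a\in G'$ with first component $s$. Since $B_\lambda$ is gauge invariant,
\[
\langle B_\lambda\Omega,E(B_\lambda)\Omega\rangle=\int_{G'}\langle Z^aB_\lambda\Omega,B_\lambda Z^a\Omega\rangle\,da .
\]
The integrand is bounded, and by \eqref{eq:abelian} it tends to $\|Z^a\Omega\|^2$. We have $\int\|Z^a\psi\|^2da=\|\psi\|^2$ for all $\psi$. By the Cauchy-Schwarz inequality, the tails of the integral are thus small uniformly in $\lambda$, and the integral tends to $1$. Since $\|E(B_\lambda)\|\le1$, we get $\|(E(B_\lambda)-B_\lambda)\Omega\|\to0$.

Dilating by $1/\lambda$, we see that $B\Omega$ is a limit of vectors from $\cW((0,1/\lambda))\Omega$. The vectors $B\Omega$ span a dense subspace of $\cH$.
\end{proof}

\subsection{Recovering the fields}

\begin{proposition}\label{prop:onto}
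If $0\in I$, then $(\sigma_0,\dots,\sigma_d)$ maps $\cW(I)$ onto $W_0\oplus\dots\oplus W_d$.
\end{proposition}
\begin{proof}
Dilation by $\lambda\le1$ preserves $\cW(I)$ and multiplies $\sigma_d$ by $\lambda^d$. So the image is the direct sum of the spaces $W'_d:=\sigma_d(\cW(I))$, and these do not depend on the interval $I\ni0$. By Proposition \ref{prop:inW}, $W':=\bigoplus W'_d$ is contained in $W$.

Differentiate \eqref{eq:symcov} along the translations and along the maps $t\mapsto t/(1-st)$. By the last statement of Proposition \ref{prop:cov}, we find that $W'$ is invariant under $L_{-1}$ and $L_1$. Since $W_0=\CC$ and $W_1=0$, both $W$ and $W'$ are spanned by the derivatives of their quasi-primary vectors.

The space $W$ is stable under complex conjugation. So for quasi-primary $w\in W_d$ and $w'\in W_{d'}$, M\"obius invariance of the two-point functions of $W$ gives
\begin{equation}\label{eq:twopoint}
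\langle Y(w,z)\Omega,Y(w',z')\Omega\rangle=\delta_{dd'}\,(w|w')\,(\ii(\bar z-z'))^{-2d},\qquad\im z,\ \im z'>0 .
\end{equation}
The Hermitian form $(w|w')$ is positive definite. Indeed, $\langle\ev(u),Y(w,z)\Omega\rangle$ is the value of $w$ on the jet of $\langle u,\kappa_{z+t}\rangle$, and that jet is arbitrary.

Suppose $W'\ne W$. Then some quasi-primary $w\ne0$ is orthogonal to all quasi-primary vectors of $W'$. By \eqref{eq:twopoint}, the non-zero vector $Y(w,\ii)\Omega$ is orthogonal to $Y(w',z)\Omega$ for all $w'\in W'$. Let $A\in\cW(J)$, with $J$ any bounded interval. By \eqref{eq:vector}, our vector is orthogonal to $e^{\ii zH}A\Omega$ for large $\im z$. By analytic continuation, it is orthogonal to $A\Omega$. This contradicts Proposition \ref{prop:cyclic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first statement follows from \eqref{eq:iota} and \eqref{eq:affine}, since dilations fix $\Omega$. The second follows from \eqref{eq:iota} and Proposition \ref{prop:dense}.

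For the third, put $\sigma_dA:=\sigma_d(\iota_1A)$. This lies in $W_d$ by Proposition \ref{prop:inW}, and the expansion is \eqref{eq:ope}. The map in Proposition \ref{prop:onto} is normal and has finite-dimensional range. By the second statement, it is therefore already surjective on the image of $\iota_\epsilon$ in $\cW((-1,1))$ for some $\epsilon$. Since $\sigma_d(\iota_\epsilon A)=\epsilon^d\sigma_d(\iota_1A)$, surjectivity on $\cL$ follows.

For the fourth, choose $\widehat w\in\cL$ with $\sigma_d\widehat w=w$ and $\sigma_{d'}\widehat w=0$ for $d'<d$. Apply the expansion with $n_j=\lfloor t_j/\epsilon\rfloor$. Its leading term is
\[
\epsilon^{d_1+\dots+d_k}\big\langle Y(w_1,\epsilon n_1)\cdots Y(w_k,\epsilon n_k)\big\rangle .
\]
By the bound in Lemma \ref{lem:ope}, the sum of the other terms is $O(\epsilon^{d_1+\dots+d_k+1})$.
\end{proof}

To finish, we describe the limit algebras without using screenings. A \emph{M\"obius covariant net} assigns von Neumann algebras to the arcs of $\RP^1$. The assignment is monotone, disjoint arcs get commuting algebras, and it is covariant under a positive energy unitary representation of $\mathrm{PSL}(2,\RR)$ with a cyclic invariant vector.

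\begin{corollary}\label{cor:net}
The vectors $Y(w,z)\Omega$ with $w\in W$ span a dense subspace of $\cH$. The formula $U(\chi)Y(w,z)\Omega=\chi'(z)^dY(w,\chi z)\Omega$, for quasi-primary $w\in W_d$, defines a unitary representation of $\mathrm{PSL}(2,\RR)$. The algebras $\cW(I)$ extend to a M\"obius covariant net for $U$ and $\Omega$. It is the only such net whose algebra on each bounded interval $I$ is contained in $\cA(I)$.
\end{corollary}
\begin{proof}
Density follows from \eqref{eq:vector} and Proposition \ref{prop:cyclic}, as in the proof of Proposition \ref{prop:onto}. Unitarity follows from \eqref{eq:twopoint}. On affine maps $U$ agrees with $\Gamma$, so the energy is positive.

We claim that $U(\chi)A\Omega=\Theta_\chi(A)\Omega$ when $A\in\cW(I)$ and $\chi$ has no pole on $\bar I$. Composing with affine maps, we may assume that $0\in I$ and $\chi(t)=t/(1-st)$. We must show that
\[
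\langle Y(w,z)\Omega,A\Omega\rangle=\langle U(\chi)Y(w,z)\Omega,\Theta_\chi(A)\Omega\rangle .
\]
By \eqref{eq:symbol} and \eqref{eq:symcov}, the two sides are derivatives of $\sigma_A$ at the points $0$ and $Q\log\chi'$, in the directions of rational functions whose only pole is $\bar z$. For small $s$ and large $z$, Lemma \ref{lem:ope} lets us replace $\sigma_A$ by $\sum_d\sigma_d(A)$. For each term $\sigma_d(A)\in W$, the identity is the M\"obius invariance of a two-point function of $W$. Analytic continuation in $z$ and $s$ proves the claim.

Next, $\cW(I)\Omega$ is dense for every $I$. Again assume $0\in I$. A vector orthogonal to this space is orthogonal to $e^{\ii zH}A_\lambda\Omega$ for $A\in\cW(I)$, $\lambda<1$ and small real $z$, and hence for all $z$ in the upper half-plane. Expanding in $\lambda$ by \eqref{eq:vector} and using Proposition \ref{prop:onto}, we see that it is orthogonal to all $Y(w,z)\Omega$. So it is zero.

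It follows that $\Ad U(\chi)=\Theta_\chi$ on $\cW(I)$. Therefore $\cW(\chi I):=U(\chi)\cW(I)U(\chi)^*$ is well defined for all $\chi$. Monotonicity and locality are checked by moving the two arcs into $\RR$, with complementary arcs handled by continuity of $U$. The same argument shows that any other net as in the statement commutes with $\cW$ on disjoint arcs. In a M\"obius covariant net, the commutant of the algebra of an arc is the algebra of the complementary arc \cite{BGL}. So the two nets contain each other.
\end{proof}

For example, let $\g=\mathfrak{sl}_2$ and let $b^2$ be irrational, so that $W$ is the Virasoro vertex algebra with $c=1+6(b+b^{-1})^2>28$. The Virasoro net is realized inside the algebras $\cA(I)$ in \cite{BSM}, so it coincides with $\cW$. Its local algebras are thus the weak closures of increasing unions of quantum Faddeev-Takhtajan-Volkov algebras.

\end{document}
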